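\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{$\bullet$ #1.}\par\nopagebreak\noindent\ignorespaces}

\title{\large\textbf{A Lagrangian Approach to the Mean-Field Limit for the\\ Relativistic Vlasov--Maxwell System with Dilute Charges}}
\author{Claude}
\date{Autonomous unpublished manuscript}

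\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}\footnotetext{\emph{2020 AMS Mathematics Subject Classification:} 35Q83, 35Q61, 35Q70, 82C40.\\
\emph{Key words: Vlasov--Maxwell system, mean-field limit, propagation of chaos, Abraham model, Lagrangian viewpoint.}}}

\begin{abstract}
We derive the three-dimensional relativistic Vlasov--Maxwell system from the Maxwell--Lorentz dynamics of $N$ rigid charges of diameter $N^{-\delta}$, for every $0<\delta<4/9$. To our knowledge, the best earlier range was $\delta<1/12$. For $\delta>1/3$ the charges are much smaller than their mean spacing, so the result covers a dilute gas. The initial positions and momenta are independent, radiation and self-interaction are retained, and the limit holds as long as the kinetic solution is smooth. The proof has two parts. The first is a stability estimate for retarded fields under a displacement of the world lines, in which no difference of accelerations appears. The second is a cluster decomposition of the particles that undergo slow close encounters.
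\end{abstract}

\section{Introduction}
\subsection{The Vlasov--Maxwell System and Its Particle Model}
This paper concerns the derivation from particle dynamics of the relativistic Vlasov--Maxwell system on $\R^3$:
\begin{equation}\label{VM}\tag{VM}
\begin{cases}
\partial_tf+\hat v\cdot\nabla_xf+(E+\hat v\times B)\cdot\nabla_vf=0,\\
\partial_tE=\nabla\times B-\mathbf j,\qquad \partial_tB=-\nabla\times E,\\
\nabla\cdot E=\varrho,\qquad \nabla\cdot B=0.
\end{cases}
\end{equation}
Here $\langle v\rangle=(1+|v|^2)^{1/2}$, $\hat v=v/\langle v\rangle$, $\varrho=\int f\ud v$ and $\mathbf j=\int\hat vf\ud v$. We write $F=(E,B)$ and $\Lambda(u)F=E+u\times B$.

The force of a point charge on itself is undefined, so the standard microscopic model is Abraham's system of rigid charges \cite{Spohn}. Fix a smooth radial function $\varphi\ge0$ of integral one, supported in $\{|x|\le1/2\}$, and let $\varphi_r=r^{-3}\varphi(\cdot/r)$. In the mean-field scaling, the particles $Z_i=(X_i,V_i)$, $1\le i\le N$, and their field $F^N$ satisfy
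\begin{equation}\label{ML}\tag{ML}
\begin{cases}
\dot X_i=\hat V_i,\qquad \dot V_i=\Lambda(\hat V_i)(\varphi_r*F^N)(t,X_i),\\[1mm]
F^N\text{ solves Maxwell's equations with }(\varrho^N,\mathbf j^N)=\frac1N\sum_j(1,\hat V_j)\,\varphi_r(x-X_j).
\end{cases}
\end{equation}
The problem is to show that \eqref{ML} converges to \eqref{VM} when $N\to\infty$ and $r\to0$. Since the particles are meant to be points, one wants at least the \emph{dilute} regime $Nr^3\to0$, in which their size is negligible compared with their spacing $N^{-1/3}$.

For instantaneous forces there is an extensive theory. Lipschitz forces were treated by Braun and Hepp \cite{BH} and Dobrushin \cite{Dob}, and forces less singular than Coulomb's by Hauray and Jabin \cite{HJ}. Serfaty and Duerinckx \cite{Ser} reached the Coulomb force for monokinetic data. For general data and a Coulomb force cut off at distance $N^{-\delta}$, Lazarovici and Pickl \cite{LP} obtained $\delta<1/3$. Gra\ss\ \cite{Grass} obtained $\delta<7/18$, and Feistl-Held and Pickl \cite{FP} obtained $\delta<5/12$. The last two works sort the particles according to the severity of their encounters.

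Much less is known when the field has its own dynamics. With $r$ fixed, Elskens, Kiessling and Ricci \cite{EKR} treated a scalar wave field, and Golse \cite{Golse} derived a regularized form of \eqref{VM}. Lazarovici \cite{Laz} derived \eqref{VM} itself, with $r=N^{-\delta}$ and $\delta<1/12$. In that range each charge overlaps a diverging number of others. The additional difficulty is radiation: the force on a particle depends on the past accelerations of all the particles.

Our starting point is the recent uniqueness theorem of In, Kim, Kim and Lee \cite{IKKL} for active scalar equations, which develops the Lagrangian method of Marchioro and Pulvirenti \cite{MP}. They bound the change of a singular integral under a rearrangement of its source by an almost Lipschitz function of the $L^\infty$ distance between two flows. No regularity of the flows enters. We prove an estimate of this kind for retarded fields, and we apply it with one of the two flows defined on only $N$ labels. This leads to the mean-field limit for all $\delta<4/9$, and in particular to a derivation of \eqref{VM} from dilute charges.

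\subsection{Preliminaries}
\head{The Limiting Solution}
We make two assumptions.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $f_0\in C_c^\infty(\R^6)$ is a probability density. The field $F_0\in L^2(\R^3)$ is bounded together with all its derivatives and satisfies the two divergence constraints.
\item\label{A2} \eqref{VM} has a smooth solution on $[0,T]$ with these data, and $f(t)$ is supported in $\{|x|\le R_0,\ |v|\le R_0\}$ for $t\le T$.
\end{enumerate}
By Kirchhoff's formula, $F$ and all its derivatives are bounded on $[0,T]\times\R^3$. Hence the characteristic flow $\bar Z(t,z)=(\bar X,\bar V)(t,z)$, which preserves volume, satisfies
\begin{equation}\label{bilip}
|\bar Z(t,z)-\bar Z(t,z')|\simeq|z-z'|,\qquad 0\le t\le T.
\end{equation}
We always assume that $0<\eps<1/9$ and
\begin{equation}\label{range}
N^{-4/9+\eps}\le r\le N^{-\eps}.
\end{equation}
Constants $c$ and $C$ may depend on $\eps$, $T$, $\varphi$ and $(f,F)$, but not on $N$ or $r$. We take $N$ large in terms of the same quantities.

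\head{Initial Data for the Particles}
Let $z_i=(x_i,v_i)$ be independent with law $f_0$. We set $Z_i(0)=z_i$ and $\bar Z_i(t)=\bar Z(t,z_i)$. A unit charge moving with constant velocity $u$ carries the field
\[
K_u(x)=\frac{1-|u|^2}{4\pi\big((1-|u|^2)|x|^2+(u\cdot x)^2\big)^{3/2}}\,(x,\,u\times x).
\]
Each particle starts with this field attached:
\begin{equation}\label{data}
F_0^N=\varphi_r*\Big(H_0+\frac1N\sum_jK_{\hat v_j}(\cdot-x_j)\Big),\qquad H_0:=F_0-\iint K_{\hat v}(\cdot-x)f_0(x,v)\ud x\ud v.
\end{equation}
Then $F_0^N$ satisfies the constraints and $\EE F_0^N=\varphi_r*F_0$. For fixed $N$ and $r$, the system \eqref{ML} is a locally Lipschitz perturbation of the free Maxwell group on $\R^{6N}\times L^2$, and it conserves $\frac1N\sum_i\langle V_i\rangle+\frac12\|F^N\|_{L^2}^2$. It therefore has a unique global solution; see \cite{KS,Spohn}. Let $H(t)$ be the free Maxwell field with divergence-free datum $H_0$. Like $F$, it is bounded on $[0,T]\times\R^3$ together with its derivatives.

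\head{Retarded Fields and Pair Impulses}
We extend all trajectories to negative times with constant velocity. Let $\theta<1$ be the speed corresponding to $|v|=R_0+1$. A $C^1$ curve $Y:(-\infty,t_*]\to\R^3$, with $t_*\le T$, is \emph{admissible} if it is affine on $(-\infty,0]$ and $C^2$ on $[0,t_*]$, and if $|\dot Y|\le\theta$ and $|Y|\le R_0+1$ on $[0,t_*]$.

Given $(t,x)$, define the retarded time $s$ by $t-s=|x-Y(s)|$, and put $\xi=x-Y(s)$, $n=\xi/|\xi|$ and $p=\dot Y(s)$. The Li\'enard--Wiechert field of $Y$ is $\cF[Y]=(E_Y,n\times E_Y)$, where
\begin{equation}\label{LW}
4\pi E_Y(t,x)=\frac{(1-|p|^2)(n-p)}{(1-n\cdot p)^3|\xi|^2}+\frac{n\times\big((n-p)\times\ddot Y(s)\big)}{(1-n\cdot p)^3|\xi|}.
\end{equation}
It solves Maxwell's equations with a unit point charge on $Y$. If $Y$ is affine on $(-\infty,t]$, it equals $K_{\dot Y(t)}(x-Y(t))$; see \cite[\S14.1]{Jackson} or \cite[Chapter 2]{Spohn}. By linearity and uniqueness for Maxwell's equations,
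\begin{equation}\label{rep}
F^N=\varphi_r*\Big(H+\frac1N\sum_j\cF[X_j]\Big),\qquad F=H+\int\cF[\bar X(\cdot,z)]f_0(z)\ud z.
\end{equation}
Let $\psi_r=\varphi_r*\varphi_r$, which is even and supported in $\{|x|\le r\}$. The \emph{pair force} and the \emph{pair impulse} are
\[
\cL[X,Y](t)=\Lambda(\dot X(t))\,(\psi_r*\cF[Y])(t,X(t)),\qquad I[X,Y](t)=\int_0^t\cL[X,Y](\tau)\ud\tau.
\]
We also need the kernels
\[
\ell(R)=\frac1{(r+R)^3}+\frac{r\log N}{(r+R)^4},\qquad \cM(d,R)=\min\Big\{\frac1{(r+R)^2},\ d\,\ell(R)\Big\}.
\]
Both change by a bounded factor when $r+R$ does. Moreover,
\begin{equation}\label{ell}
\int_{|x|\le C}\ell(|x|)\ud x\le C\log N,\qquad \ell(R)\le\frac{2\log N}{r\,(r+R)^2}.
\end{equation}
The following stability estimate is proved in Section~\ref{sec2}.

\begin{proposition}\label{stab}
Let $X,Y,\bar X,\bar Y$ be admissible curves with accelerations bounded by $A$, such that $X=\bar X$ and $Y=\bar Y$ on $(-\infty,0]$. Let $d(\tau)=\omega e^{\beta\tau}$ with $\omega\ge1/N$ and $\beta\ge1$. Suppose that on $[0,t_*]$
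\[
|X-\bar X|,\ |Y-\bar Y|\le d,\qquad |\dot X-\dot{\bar X}|,\ |\dot Y-\dot{\bar Y}|\le\beta d.
\]
Then, with $R=|X-Y|$ and $\bar R=|\bar X-\bar Y|$, we have for $t\le t_*$
\[
\big|I[X,Y](t)-I[\bar X,\bar Y](t)\big|\le C_A\int_0^t\Big(\cM(d,R)+\cM(d,\bar R)+\frac{\beta d}{(r+\bar R)^2}\Big)\ud\tau+\frac{C_A\,d(t)}{(r+\bar R(t))^2}.
\]
The constant $C_A$ does not depend on $\omega$ or $\beta$.
\end{proposition}

\subsection{Main Results}
The main theorem says that every particle follows its characteristic, and that all but a small fraction do so to within one diameter.

\begin{theorem}\label{main}
Assume \ref{A1}, \ref{A2} and \eqref{range}, and let $N$ be large. With probability at least $1-CN^{-1/3}$, there is a set $\cB\subset\{1,\dots,N\}$ with $\#\cB\le N^{2/3+\eps}$ such that the solution of \eqref{ML} with data \eqref{data} satisfies
\[
\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|\le\begin{cases}r,&i\notin\cB,\\ N^{-5/18},&i\in\cB.\end{cases}
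\]
If $r\ge N^{-1/3+\eps}$, then $\cB$ is empty.
\end{theorem}

\begin{corollary}\label{cor}
Let $r=r_N$ satisfy \eqref{range}, let $\mu^N(t)=\frac1N\sum_i\delta_{Z_i(t)}$, and let $W_1$ be the Wasserstein distance. Under \ref{A1} and \ref{A2},
\[
\sup_{t\le T}\Big(W_1\big(\mu^N(t),f(t)\big)+\|F^N(t)-F(t)\|_{L^2(\R^3)}\Big)\longrightarrow0\quad\text{in probability}.
\]
For fixed $k$ and $t\le T$, the law of $(Z_1,\dots,Z_k)(t)$ converges weakly to $f(t)^{\otimes k}$.
\end{corollary}

\head{Comparison with Earlier Derivations}
The closest result that we know is \cite{Laz}, with $\delta<1/12$. Our initial field differs slightly from the one used there, since we attach to each charge its comoving field rather than the field of a charge at rest. For $\delta>1/3$ we have $\|\varrho^N\|_{L^\infty}\ge c/(Nr^3)\to\infty$, so arguments that rely on a bounded microscopic density cannot reach this range. The exponent $4/9$ also exceeds the exponent $5/12$ obtained in \cite{FP} for the electrostatic problem.

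\head{Length of the Time Interval}
There is no smallness condition on $T$ or on the data. By Glassey and Strauss \cite{GS}, assumption \ref{A2} holds for some $T>0$ and persists as long as the momenta stay bounded. The main theorem of the recent preprint \cite{OAI} states that for all data as in \ref{A1} the solution is global, smooth, and compactly supported in phase space on finite time intervals. Granting that theorem, our results hold for every $T$. It is not used in our proofs.

\head{What Remains Open}
The electromagnetic self-energy per unit mass is of order $1/(Nr)$, so one expects \eqref{VM} to be the limit whenever $Nr\to\infty$. We do not treat the range $N^{-1}\ll r\lesssim N^{-4/9}$.

\subsection{Proof of the Main Theorem and Idea of Proofs}
\head{Scales and Clusters}
Set
\[
m=\lfloor N^{\eps/10}\rfloor,\qquad h=N^{-5/18},\qquad w_0=\frac{N^{-1/9}}m,\qquad \Theta=\frac{Nr}{m^2},\qquad \beta=(\log N)^{2/3}.
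\]
Then $h/w_0\to0$, and \eqref{range} gives
\begin{equation}\label{par}
Nh^2w_0^4=m^{-4},\qquad Nr^2w_0\ge m^{19},\qquad Nrh^2\ge m^{10},\qquad r\le m^{-10},\qquad m\le N^{1/90}.
\end{equation}
For $z,z'\in\operatorname{supp}f_0$, let $\bar R(t)=|\bar X(t,z)-\bar X(t,z')|$ and
\[
w=|z-z'|,\qquad b=\min_{[0,T]}\bar R,\qquad q=\int_0^T\frac{\mathrm dt}{(r+\bar R(t))^2}.
\]
We add subscripts $ij$ when $(z,z')=(z_i,z_j)$. A pair of distinct indices is called
\[
\text{\emph{strong} if }q>\Theta,\qquad\text{\emph{linked} if }b\le h\text{ and }w\le w_0,\qquad\text{\emph{tight} if }w\le h.
\]
A \emph{cluster} is a connected component of the graph of linked pairs. An index is \emph{bad} if its cluster contains a member of a strong pair, and \emph{good} otherwise. Let $\cB$ be the set of bad indices. Let $\cW_i$ be the set of $j\ne i$ such that $(i,j)$ is not strong. The tolerances for good and bad particles are
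\[
d_\cG(t)=\frac rm\,e^{\beta t},\qquad d_\cB(t)=\frac h{m^3}\,e^{\beta t},
\]
and $d_i$ denotes the one that applies to $i$. Since $\beta e^{\beta T}=N^{o(1)}$,
\begin{equation}\label{small}
\beta d_\cG\le r/8,\qquad \beta d_\cB\le h/(8m^2)\qquad\text{on }[0,T].
\end{equation}
Since $q\le T/r^2$, we also have
\begin{equation}\label{nonempty}
\cB\ne\emptyset\quad\Longrightarrow\quad r^3\le Tm^2/N\quad\Longrightarrow\quad r\le h/m^2\ \text{ and }\ d_\cG\le d_\cB.
\end{equation}
Finally, write $I_{ij}=I[X_i,X_j]$ and $\bar I_{ij}=I[\bar X_i,\bar X_j]$, and define the consistency error
\[
\cC_i(t)=\frac1N\sum_{j\in\cW_i}\bar I_{ij}(t)-\int I[\bar X_i,\bar X(\cdot,z)](t)f_0(z)\ud z.
\]

\head{Proof of the Main Theorem}
The first step concerns only the independent characteristics.

\begin{proposition}\label{typ}
With probability at least $1-CN^{-1/3}$, the following hold for all $i$, $t\le T$, $x\in\R^3$ and $\rho\ge0$.
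\begin{enumerate}[label=\textup{(T\arabic*)}]
\item\label{T1} Strong pairs and tight pairs are linked. Every cluster has fewer than $m$ members, and no index has two tight partners.
\item\label{T2} We have $\#\cB\le CmN^{2/3}$ and
\[
\#\{j:|\bar X_j(t)-x|\le\rho\}\le C(N\rho^3+m),\qquad \#\{j\in\cB:|\bar X_j(t)-x|\le\rho\}\le Cm^2(1+\rho^3/h^3).
\]
\item\label{T3} $\displaystyle\frac1N\sum_{j\in\cB:\ b_{ij}\le h,\ w_{ij}>w_0}\frac1{rw_{ij}}\le\frac rm$.
\item\label{T4} $|\cC_i(t)|\le Cr/m$.
\item\label{T5} $\displaystyle\frac1N\sum_{j\in\cW_i}\int_0^te^{\beta\tau}\ell(\bar R_{ij})\ud\tau\le C\frac{\log N}\beta\,e^{\beta t}$.
\item\label{T6} If $r\le h/m^2$, then every $X\in C^1([0,t])$ with $|X-\bar X_i|+|\dot X-\dot{\bar X}_i|\le h$ satisfies
\[
\frac1N\sum_{j:\ w_{ij}>w_0}\int_0^t\cM(d_\cB,|X-\bar X_j|)\ud\tau\le C\frac{\log N}\beta\,d_\cB(t).
\]
\end{enumerate}
\end{proposition}

The second step is deterministic.

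\begin{proposition}\label{boot}
Assume \ref{T1}--\ref{T6}. Let $t_*\le T$, and suppose that
\begin{equation}\label{H}
|V_i(t)-\bar V_i(t)|\le\beta d_i(t)\qquad\text{for all }i\text{ and all }t\le t_*.
\end{equation}
Then \eqref{H} holds with $\frac34\beta d_i(t)$ in place of $\beta d_i(t)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Work on the event of Proposition~\ref{typ}, and let $t_*$ be the largest time in $[0,T]$ for which \eqref{H} holds. By Proposition~\ref{boot} and continuity, $t_*=T$. The map $v\mapsto\hat v$ is $1$-Lipschitz, so $|X_i-\bar X_i|\le d_i$. The bounds on $Z_i-\bar Z_i$ now follow from \eqref{small}. The statements about $\cB$ follow from \ref{T2} and \eqref{nonempty}.
\end{proof}

\head{Ideas of Proof}
As in \cite{IKKL}, we compare the two flows at equal labels. If the sources move by $d$, each dyadic shell around the observer changes the field by $O(d)$, and the total is $d\log N$. Because the equation of motion is of second order, this costs only a factor $N^{o(1)}$. We borrow this last observation, and its combination with the law of large numbers, from \cite{LP}.

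Radiation does not fit this count directly. It depends on accelerations, and these fluctuate by about $N^{-1/3}$, which exceeds $r$ in the dilute regime. In \cite{IKKL}, terms that are too large to be estimated separately are removed by summation by parts across shells. Here we integrate by parts along the observer's world line. This is possible because the retarded time advances at a rate bounded above and below. That fact underlies \cite{GS}, and time-integrated forces are also central in \cite{CI,OAI}.

It remains to handle slow close encounters. The division into good and bad particles is taken from \cite{Grass,FP}. An encounter at relative speed $w$ transfers momentum at most $C/(Nrw)$. This exceeds $r$ only if $w\lesssim(Nr^2)^{-1}$, and it exceeds $w$ itself only if $w\lesssim(Nr)^{-1/2}$. In the latter case we use an approximate law of action and reaction, which keeps the deflection near the scale $(Nr)^{-1/2}$. A deflected particle can then disturb about $N(Nr)^{-1}(Nr^2)^{-4}$ others. This number is small exactly when $r\gg N^{-4/9}$, and then the clusters are small.

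\subsection*{Organization of the paper}
Sections~\ref{sec2}, \ref{sec3} and \ref{sec4} prove Propositions~\ref{stab}, \ref{typ} and \ref{boot}, respectively. Corollary~\ref{cor} is proved in the Appendix.

\subsection*{Declaration of AI Use}
This paper was written by an AI system.

\section{Proof of Proposition \ref{stab}}\label{sec2}
We write \eqref{LW} as $\cF[Y]=k_2(\xi,p)+k_1(\xi,p)\ddot Y(s)$. Here $k_a$ is smooth for $\xi\ne0$ and $|p|<1$, and homogeneous of degree $-a$ in $\xi$. Any such kernel $k$ satisfies, uniformly for $|p|\le\theta$,
\begin{equation}\label{twopoint}
|k(\xi,p)-k(\bar\xi,p)|\le C\rho^{-a}\min\{1,|\xi-\bar\xi|/\rho\},\qquad\rho=\min\{|\xi|,|\bar\xi|\}.
\end{equation}
Indeed, use the mean value theorem if $|\xi-\bar\xi|\le\rho/2$, and the triangle inequality otherwise. We also use the elementary bound
\begin{equation}\label{avg}
\int\psi_r(y)|x-y|^{-a}\ud y\le C(r+|x|)^{-a},\qquad a=1,2.
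\end{equation}

\begin{lemma}\label{ret}
Let $Y$ and $\bar Y$ have speed at most $\theta$. Let $(s,\xi)$ be the retarded quantities of $(t,x)$ with respect to $Y$, and let $(\bar s,\bar\xi)$ be those of $(t,\bar x)$ with respect to $\bar Y$. Then
\[
\tfrac12|x-Y(t)|\le|\xi|\le C|x-Y(t)|,\qquad |s-\bar s|+|\xi-\bar\xi|\le C\big(|x-\bar x|+|Y(\bar s)-\bar Y(\bar s)|\big).
\]
\end{lemma}
\begin{proof}
The first claim follows from $|Y(t)-Y(s)|\le\theta|\xi|$. The function $\sigma\mapsto\sigma+|x-Y(\sigma)|$ has slope at least $1-\theta$ and equals $t$ at $s$. At $\bar s$ it differs from $t$ by at most $|x-\bar x|+|Y(\bar s)-\bar Y(\bar s)|$. This bounds $|s-\bar s|$, and hence $|\xi-\bar\xi|$.
\end{proof}

\begin{lemma}\label{force}
Let $X$ and $Y$ be admissible, and let $R=|X(t)-Y(t)|$. Then
\begin{equation}\label{f1}
|\cL[X,Y](t)|\le\frac C{(r+R)^2}+\frac C{r+R}\sup\big\{|\ddot Y(s)|:s\le t-\tfrac12(R-r)_+\big\}.
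\end{equation}
If both accelerations are bounded by $A$, then
\begin{equation}\label{f2}
|\cL[X,Y](t)|\le\frac{C_A}{(r+R)^2},\qquad
\big|\cL[X,Y](t)+\cL[Y,X](t)\big|\le C_A\Big(\frac{|\dot X(t)-\dot Y(t)|}{r^2}+\frac1r\Big).
\end{equation}
In particular, the self-force satisfies $|\cL[X,X]|\le C_A/r$.
\end{lemma}
\begin{proof}
The bound \eqref{f1} follows from \eqref{LW}, Lemma~\ref{ret} and \eqref{avg}. It implies the first bound in \eqref{f2}, since $R\le C$.

Let $Y^0$ be the tangent line to $Y$ at time $t$, and let $D=|x-Y(t)|$. Lemma~\ref{ret} with $\bar Y=Y^0$ and $\bar x=x$ gives $|\xi|\simeq|\bar\xi|\simeq D$ and $|\xi-\bar\xi|\le C_AD^2$. Also $|p-\dot Y(t)|\le C_AD$. By \eqref{twopoint},
\[
\big|\cF[Y](t,x)-K_{\dot Y(t)}(x-Y(t))\big|\le C_A/D.
\]
Hence $\cL[X,Y]=\Lambda(\dot X)(\psi_r*K_{\dot Y})(X-Y)+O(1/r)$. The function $\psi_r*K_u$ is odd, and both it and its $u$-gradient are bounded by $Cr^{-2}$. Adding the same formula with $X$ and $Y$ exchanged gives the second bound in \eqref{f2}.
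\end{proof}

\begin{proof}[Proof of Proposition~\ref{stab}]
In this proof, constants may depend on $A$.

\head{Reduction to a line integral}
The ranges of $X-Y$ and $\bar X-\bar Y$ are null sets. Fix $y$ outside both, with $|y|\le r$. Let $s(\tau)$, $\xi(\tau)$ and $p(\tau)$ be the retarded quantities of $(\tau,X(\tau)-y)$ with respect to $Y$. Put $u=\dot X(\tau)$ and $\Gamma=(\xi,u,p)$. Define $\bar s$ and $\bar\Gamma=(\bar\xi,\bar u,\bar p)$ in the same way from $\bar X$ and $\bar Y$.

Differentiating $\tau-s=|\xi|$ gives
\[
\dot s=\frac{1-n\cdot u}{1-n\cdot p}\simeq1.
\]
Thus $\Gamma$ and $\bar\Gamma$ are Lipschitz with constant $C$, and $\dot p=\ddot Y(s)\dot s$ almost everywhere. Consequently,
\[
\Lambda(u)\cF[Y](\tau,X-y)=g_2(\Gamma)+g_1(\Gamma)\dot p,\qquad g_2=\Lambda(u)k_2,\quad g_1=\frac{1-n\cdot p}{1-n\cdot u}\Lambda(u)k_1.
\]
The kernel $g_a$ is smooth and homogeneous of degree $-a$ in $\xi$. Note that $0<|\xi|,|\bar\xi|\le C$ and $\Gamma(0)=\bar\Gamma(0)$.

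By Lemma~\ref{ret}, $|s-\bar s|+|\xi-\bar\xi|\le Cd(\tau)$. Since $d(\bar s)=d(\tau)e^{-\beta|\bar\xi|}$, we get
\begin{equation}\label{dp}
|p-\bar p|\le A|s-\bar s|+\beta d(\bar s)\le Cd(\tau)\min\{\beta,|\bar\xi|^{-1}\}.
\end{equation}

\head{Estimates for the kernels}
Let $\nu_d(\xi)=\min\{|\xi|^{-2},d|\xi|^{-3}\}$. We change $\xi$ first and $(u,p)$ second. By \eqref{twopoint} and \eqref{dp},
\begin{equation}\label{dg}
|g_a(\Gamma)-g_a(\bar\Gamma)|\le C\big(\nu_d(\xi)+\nu_d(\bar\xi)+\beta d\,|\bar\xi|^{-2}\big),\qquad a=1,2.
\end{equation}
For $a=2$, this controls the first term of the force.

\head{Estimates for the radiation term}
Integration by parts gives
\begin{align*}
\int_0^t\big(g_1(\Gamma)\dot p-g_1(\bar\Gamma)\dot{\bar p}\big)\ud\tau
&=\int_0^t\big(g_1(\Gamma)-g_1(\bar\Gamma)\big)\dot p\ud\tau-\int_0^t\frac{\mathrm d}{\mathrm d\tau}\big[g_1(\bar\Gamma)\big](p-\bar p)\ud\tau\\
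&\quad+g_1(\bar\Gamma(t))\big(p(t)-\bar p(t)\big).
\end{align*}
The first integrand is controlled by \eqref{dg}, because $|\dot p|\le C$. The second is at most $C\beta d\,|\bar\xi|^{-2}$ by \eqref{dp}. The boundary term is at most $Cd(t)|\bar\xi(t)|^{-2}$, again by \eqref{dp}.

\head{Averaging over the charge}
By Lemma~\ref{ret}, $|\xi|\simeq|X-Y-y|$ and $|\bar\xi|\simeq|\bar X-\bar Y-y|$. We integrate the preceding bounds against $\psi_r(y)$. In view of \eqref{avg}, it remains to check that
\[
(\psi_r*\nu_d)(x)\le Cd\,\ell(|x|).
\]
For $|x|>2r$, the left side is at most $Cd|x|^{-3}$. For $|x|\le2r$, it is at most $Cr^{-3}\int_{|\xi|\le3r}\nu_d\le Cr^{-3}d\log N$, since $d\ge1/N$.
\end{proof}

\section{Proof of Proposition \ref{typ}}\label{sec3}
We begin with two facts about a single pair of characteristics.

\begin{lemma}\label{cross}
There is $c_0>0$ with the following property. Let $z\ne z'$ belong to $\operatorname{supp}f_0$, let $\bar y=\bar X(\cdot,z)-\bar X(\cdot,z')$, and let $t\le T$. If $y\in C^1([0,t])$ satisfies $|y-\bar y|+|\dot y-\dot{\bar y}|\le c_0w$, then for all $\rho>0$
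\[
\big|\{\tau\le t:|y(\tau)|\le\rho\}\big|\le\frac{C\rho}w,\qquad\int_0^t\frac{\mathrm d\tau}{(\rho+|y|)^2}\le\frac C{\rho w}.
\]
\end{lemma}
\begin{proof}
By \eqref{bilip} and the Lipschitz bound on $F$, we have $c_1w\le|\bar y|+|\dot{\bar y}|\le Cw$ and $|\ddot{\bar y}|\le Cw$ for some $c_1>0$. Take $c_0=c_1/8$. Split $[0,T]$ into a bounded number of intervals on which $\bar y$ and $\dot{\bar y}$ vary by at most $c_0w$. On each interval, either $|y|\ge c_1w/4$ throughout, or $\dot y\cdot e\ge c_1w/4$ throughout for a fixed unit vector $e$. In both cases the first bound holds. The second follows from the first by the layer-cake formula.
\end{proof}

\begin{lemma}\label{mom}
Let $z'$ have law $f_0$. Uniformly in $z\in\operatorname{supp}f_0$ and $w'\ge h$,
\[
\EE q^2\le C\log N,\qquad\EE q^4\le Cr^{-2}\log N,\qquad\PP(b\le h,\ w\le w')\le Ch^2w'^4.
\]
\end{lemma}
\begin{proof}
Let $g=(r+\bar R)^{-1}$ and $k\in\{2,4\}$. We split $[0,T]$ according to whether $g\le1/\rho$. Lemma~\ref{cross} then gives
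\[
q\le\frac C{\rho w}+\rho^{k-1}\int_0^Tg^{k+1}\ud t.
\]
The choice $\rho=2C/(qw)$ yields $q^k\le Cw^{1-k}\int_0^Tg^{k+1}\ud t$. At each time we change variables to $(x,v)=\bar Z(t,z')-\bar Z(t,z)$. By \eqref{bilip} and the boundedness of $f_0$,
\[
\EE q^k\le C\iint_{|x|,|v|\le2R_0}\frac{\mathrm dx\ud v}{(r+|x|)^{k+1}(|x|+|v|)^{k-1}}.
\]
This gives the first two bounds.

Suppose that $b\le h$ and $w\le w'$. Then the event $\{\bar R(t)\le2h,\ |\bar V(t,z)-\bar V(t,z')|\le Cw'\}$ holds on a set of times of measure at least $ch/w'$. At a fixed time it has probability at most $Ch^3w'^3$. Fubini's theorem gives the last bound.
\end{proof}

By Lemma~\ref{mom}, Markov's inequality and \eqref{par}, uniformly in $z$,
\begin{equation}\label{deg}
N\,\PP(\text{linked})\le Cm^{-4},\qquad N\,\PP(\text{strong})\le\frac{Cm^8\log N}{(Nr^2)^3}\le N^{-1/3}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{typ}]
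We discard one event of probability at most $CN^{-1/3}$, and at most $N^C$ further events, each of probability at most $Ne^{-m}$.

\head{Estimates for the clusters}
Tight pairs are linked because $b\le w$. For a strong pair, $\Theta<q\le\min\{C/(rw),T/b^2\}$. By \eqref{par}, this gives $w\le w_0$ and $b\le h$, so the pair is linked.

The probability that some index has two tight partners is at most $N^3(Ch^6)^2=CN^{-1/3}$. A cluster with at least $m$ members contains a tree of links on $m$ vertices. Integrating out the leaves one at a time, we bound the probability of this by
\[
\binom Nm m^{m-2}\Big(\frac{Cm^{-4}}N\Big)^{m-1}\le Ne^{-m}.
\]
This proves \ref{T1}.

\head{Estimates for the bad indices}
A \emph{witness} for $j$ is a sequence of distinct indices $j=j_0,\dots,j_k$, with $k\ge1$, in which consecutive indices are linked and the last pair is strong. Every bad index has a witness: take a shortest path to a member of a strong pair, and append its partner.

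Let $S\subset\R^6$ be measurable. By \eqref{deg}, the expected number of witnesses with $z_{j_0}\in S$ is at most $\lambda:=2N^{2/3}\int_Sf_0$. Disjoint witnesses involve independent variables. Hence the probability that there are $l$ disjoint ones is at most $\lambda^l/l!$, which is at most $e^{-m}$ if $l\ge m+e^2\lambda$. Witnesses in different clusters are disjoint. So, given \ref{T1}, outside an event of probability $e^{-m}$ we have
\begin{equation}\label{badcount}
\#\{j\in\cB:z_j\in S\}\le Cm\Big(m+N^{2/3}\int_Sf_0\Big).
\end{equation}
The same holds if $S$ depends on one point $z_i$. In that case we condition on $z_i$ and set aside the cluster of $i$, which has fewer than $m$ members.

Taking $S=\R^6$ bounds $\#\cB$. Next take $S=\{z:|\bar X(t,z)-x|\le2h\}$, where $(t,x)$ runs over an $h$-net of a bounded region. Here $N^{2/3}\int_Sf_0\le CN^{2/3}h^3\le1$. All speeds are less than one, so every ball of radius $h$ contains at most $Cm^2$ of the points $\bar X_j(t)$ with $j\in\cB$, at every time. A covering argument gives the last bound in \ref{T2}.

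Finally, take $S=\{z':b(z_i,z')\le h,\ |z_i-z'|\le w'\}$ with $w'=2^kw_0\le8R_0$. By Lemma~\ref{mom}, the sum in \ref{T3} is at most
\[
\frac C{Nr}\sum_{w'}\frac{m(m+N^{2/3}h^2w'^4)}{w'}\le\frac{Cm^2}{Nrw_0}+\frac{CmN^{-8/9}}r\le\frac rm.
\]

\head{Estimates for sums of independent terms}
We use Bernstein's inequality in the following form. Consider at most $N$ independent copies $\zeta_j$ of a variable with $|\zeta|\le M$. Outside an event of probability $2e^{-m}$,
\begin{equation}\label{bern}
\frac1N\Big|\sum_j(\zeta_j-\EE\zeta)\Big|\le C\Big(\frac{m\,\EE\zeta^2}N\Big)^{1/2}+\frac{CmM}N.
\end{equation}
If $\zeta\ge0$, this implies $\frac1N\sum_j\zeta_j\le C(\EE\zeta+mM/N)$.

Let $\rho_0=(m/N)^{1/3}$. We apply this to the indicator of $\{|\bar X_j(t)-x|\le2\rho_0\}$, with $(t,x)$ in a $\rho_0$-net. Since $\varrho$ is bounded, the remaining bound in \ref{T2} follows by covering. In the rest of the proof we condition on $z_i$ and sum over $j\ne i$.

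For \ref{T4}, let $\zeta_j=\bar I_{ij}(t)\mathbf 1_{q_{ij}\le\Theta}$. By \eqref{f2}, $|\bar I_{ij}|\le Cq_{ij}$. Hence $M=C\Theta$ and $\EE\zeta^2\le C\log N$. The truncation changes the mean by at most $C\EE q^2/\Theta$, and omitting $j=i$ costs $C/N$. Therefore
\[
|\cC_i(t)|\le C\Big(\frac{m\log N}N\Big)^{1/2}+\frac{Cm\Theta}N+\frac{C\log N}\Theta+\frac CN\le\frac{Cr}m.
\]
The function $\cC_i$ is Lipschitz with constant $Cr^{-2}\le CN$. So it suffices to have this bound on a time grid of mesh $N^{-2}$.

For \ref{T5}, let $J=[k/\beta,(k+1)/\beta]\cap[0,T]$ and $\zeta_j=\mathbf 1_{q_{ij}\le\Theta}\int_J\ell(\bar R_{ij})\ud\tau$. By \eqref{ell}, $\EE\zeta\le C\beta^{-1}\log N$ and $M=CNm^{-2}\log N$. Thus $\frac1N\sum_j\zeta_j\le C\beta^{-1}\log N$. We multiply by $e^{k+1}$ and sum over $k\le\beta t$.

\head{Estimates along perturbed curves}
Assume that $r\le h/m^2$. Split $[0,T]$ into at most $Ch/r$ intervals $J$ of length at most $r/h$. For $y\in r\mathbb Z^3$ with $|y|\le2h$, let
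\[
\zeta_j=\mathbf 1_{w_{ij}>w_0}\int_J\cM\big(d_\cB(\tau),|\bar X_i+y-\bar X_j|\big)\ud\tau.
\]
Since $2h\le c_0w_0$, Lemma~\ref{cross} gives $M=C/(rw_0)$. By \eqref{ell}, $\EE\zeta\le C\log N\int_Jd_\cB$. So we may assume that, for all $i$, $J$ and $y$,
\[
\frac1N\sum_j\zeta_j\le C\log N\int_Jd_\cB\ud\tau+\frac{Cm}{Nrw_0}.
\]
Now let $X$ be as in \ref{T6}. On $J\cap[0,t]$, the difference $X-\bar X_i$ varies by at most $r$. It therefore stays within $2r$ of one of the points $y$. We sum over the intervals that meet $[0,t]$ and use $\beta r/h\le1$. The left side of \ref{T6} is then at most
\[
C\frac{\log N}\beta\,d_\cB(t)+\frac{Chm}{Nr^2w_0}.
\]
By \eqref{par}, the last term is at most $d_\cB(0)$. This proves \ref{T6}.
\end{proof}

\section{Proof of Proposition \ref{boot}}\label{sec4}
\begin{proof}[Proof of Proposition~\ref{boot}]
We work on $[0,t_*]$ and write $R_{ij}=|X_i-X_j|$. By \eqref{H} and \eqref{small}, every $X_i$ is admissible, and
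\begin{equation}\label{dev}
|X_i-\bar X_i|\le d_i,\qquad|\dot X_i-\dot{\bar X}_i|\le\beta d_i.
\end{equation}

\head{Estimates for the accelerations}
Good particles are within $r$ of their characteristics, and bad particles are within $h$. Since $m^2h^{-3}\le N$, \ref{T2} gives
\[
\#\{j:R_{ij}\le\rho\}\le C\big(N(\rho+r)^3+m^2\big).
\]
By the layer-cake formula, every nonincreasing $g\ge0$ satisfies
\begin{equation}\label{sum}
\frac1N\sum_jg(R_{ij})\le C\int_{|x|\le2R_0+2}g(|x|)\ud x+C\Big(r^3+\frac{m^2}N\Big)g(0).
\end{equation}
The same holds for $\bar R_{ij}$. In particular, $\frac1N\sum_j(r+R_{ij})^{-2}\le C$ and $\frac1N\sum_j(r+\bar R_{ij})^{-2}\le C$.

For $\gamma\ge1$, let $A_\gamma=\max_j\sup_{0\le t\le t_*}e^{-\gamma t}|\dot V_j(t)|$, which is finite. By \eqref{rep}, \eqref{f1} and \eqref{sum},
\[
A_\gamma\le C+CA_\gamma\sup_{i,t}\frac1N\sum_j\frac{e^{-\gamma(R_{ij}-r)_+/2}}{r+R_{ij}}\le C+CA_\gamma\Big(\gamma^{-2}+r^2+\frac{m^2}{Nr}\Big).
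\]
Fixing $\gamma$ large, independently of $N$, we find that all accelerations are bounded by a constant. Hence \eqref{f2} and Proposition~\ref{stab} apply with uniform constants.

If $w_{ij}>h$, then \eqref{dev} and \eqref{small} show that Lemma~\ref{cross} applies to $y=X_i-X_j$. Therefore
\begin{equation}\label{kick}
|I_{ij}|+|\bar I_{ij}|\le\frac C{rw_{ij}}\qquad\text{whenever }w_{ij}>h.
\end{equation}

\head{Decomposition of the error}
By \eqref{rep},
\begin{equation}\label{dec}
V_i-\bar V_i=\frac1N\sum_{j\in\cW_i}(I_{ij}-\bar I_{ij})+\frac1N\sum_{j:\ (i,j)\text{ strong}}I_{ij}+\mathcal R_i,
\end{equation}
where
\begin{align*}
\mathcal R_i(t)=\cC_i(t)+\frac1NI_{ii}(t)&+\int_0^t\Big(\Lambda(\dot X_i)(\psi_r*H)(X_i)-\Lambda(\dot{\bar X}_i)(\psi_r*H)(\bar X_i)\Big)\ud\tau\\
&+\int_0^t\Lambda(\dot{\bar X}_i)(\psi_r*F-F)(\bar X_i)\ud\tau.
\end{align*}
These four terms are bounded by $Cr/m$, $C/(Nr)$, $Cd_i(t)$ and $Cr^2$, respectively. Here we used \ref{T4}, Lemma~\ref{force}, \eqref{dev} and the evenness of $\psi_r$. By \eqref{par} and \eqref{nonempty}, $|\mathcal R_i|\le Cd_i$.

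If $i$ is bad and has a tight partner $k$, set $P_i=\frac1NI_{ik}$. Otherwise set $P_i=0$. We claim that
\begin{equation}\label{claim}
V_i-\bar V_i=P_i+e_i,\qquad|e_i(t)|\le C\frac{\log N}\beta\,d_i(t).
\end{equation}
To prove this we use the following consequence of \ref{T5} and \eqref{sum}, valid for every $i$:
\begin{equation}\label{ref}
\frac1N\sum_{j\in\cW_i}\bigg[\int_0^t\Big(d_i\,\ell(\bar R_{ij})+\frac{\beta d_i}{(r+\bar R_{ij})^2}\Big)\ud\tau+\frac{d_i(t)}{(r+\bar R_{ij}(t))^2}\bigg]\le C\frac{\log N}\beta\,d_i(t).
\end{equation}

\head{Estimates for a good particle}
If $i$ is good, it belongs to no strong pair and is linked to no bad index. There are three kinds of indices $j\ne i$.

(a) \emph{$j$ is good.} Then $|R_{ij}-\bar R_{ij}|\le r/4$, so $\cM(d_\cG,R_{ij})\le Cd_\cG\,\ell(\bar R_{ij})$. We apply Proposition~\ref{stab} with $d=d_\cG$, and then \eqref{ref}.

(b) \emph{$j$ is bad and $b_{ij}\le h$.} Then $w_{ij}>w_0$. By \eqref{kick} and \ref{T3}, these indices contribute at most $Cr/m$.

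(c) \emph{$j$ is bad and $b_{ij}>h$.} Then $R_{ij}\ge\bar R_{ij}/2$. Proposition~\ref{stab} with $d=d_\cB$ gives
\[
|I_{ij}-\bar I_{ij}|(t)\le Ch\log N\Big(\int_0^t\bar R_{ij}^{-3}\ud\tau+\bar R_{ij}(t)^{-3}\Big).
\]
By \ref{T2}, at each time the sum of $\bar R_{ij}^{-3}$ over these indices is at most $Cm^2h^{-3}\log N$. Their contribution is therefore at most $Cm^2(\log N)^2/(Nh^2)$, which is at most $r/m$ by \eqref{par}.

This proves \eqref{claim} for good $i$.

\head{Estimates for a bad particle}
If $i$ is bad, then $d_j\le d_i=d_\cB$ for all $j$, by \eqref{nonempty}. There are four kinds of indices $j\ne i$. Strong partners of $i$ occur only in the last.

(a) \emph{$b_{ij}>h$.} Then $R_{ij}\ge\bar R_{ij}/2$. We apply Proposition~\ref{stab} with $d=d_\cB$, and then \eqref{ref}.

(b) \emph{$b_{ij}\le h$, $w_{ij}>w_0$, and $j$ is bad.} As before, \eqref{kick} and \ref{T3} give $Cr/m$.

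(c) \emph{$b_{ij}\le h$, $w_{ij}>w_0$, and $j$ is good.} We apply Proposition~\ref{stab} with $d=d_\cB$. The terms involving $\bar R_{ij}$ are covered by \eqref{ref}. Since $|X_j-\bar X_j|\le r/8$, we have $\cM(d_\cB,R_{ij})\le C\cM(d_\cB,|X_i-\bar X_j|)$. The remaining term is thus covered by \ref{T6} with $X=X_i$.

(d) \emph{$j$ is linked to $i$.} There are fewer than $m$ such indices. A term $\bar I_{ij}$ appears in \eqref{dec} only if $q_{ij}\le\Theta$, so these terms contribute at most $Cm\Theta/N=Cr/m$. By \eqref{kick} and \eqref{par}, the terms $I_{ij}$ with $w_{ij}>h$ contribute at most $Cm/(Nrh)\le Ch/m^9$. What remains is $P_i$.

This completes the proof of \eqref{claim}. Since $\beta^{-2}\log N\to0$, the proposition follows for every $i$ with $P_i=0$.

\head{Estimates for a tight pair}
Let $i$ be bad with tight partner $k$. By \ref{T1}, $k$ is also bad, and $i$ is its only tight partner. Fix $t\le t_*$ and set
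\[
\kappa=\beta d_\cB(t),\qquad y=X_i-X_k,\qquad U=V_i-V_k.
\]
Below, $o(\kappa)$ denotes a quantity whose ratio to $\kappa$ tends to zero uniformly as $N\to\infty$. By \eqref{claim}, $e_i$ and $e_k$ are $o(\kappa)$ on $[0,t]$. So it suffices to prove that $|P_i(t)|<\kappa/2$. Since $\kappa\ge h/m^3$, \eqref{par} gives
\begin{equation}\label{okappa}
\frac1{Nr\kappa}+\frac1{Nr}+\frac\kappa{Nr^2}=o(\kappa).
\end{equation}

If $c_0w_{ik}\ge4\kappa$, then Lemma~\ref{cross} applies to $y$ on $[0,t]$. It gives $|P_i(t)|\le C/(Nrw_{ik})=o(\kappa)$.

Suppose instead that $c_0w_{ik}<4\kappa$. Then $|\dot y|\le|U|\le C\kappa$ on $[0,t]$. The second bound in \eqref{f2}, together with \eqref{okappa}, shows that $P_i+P_k=o(\kappa)$ on $[0,t]$.

Let $t_0=\max\{0,t-\beta^{-1/2}\}$. If $t_0=0$, then $P_i(t_0)=0$. Otherwise \eqref{H} gives $|V_i-\bar V_i|(t_0)\le\kappa e^{-\sqrt\beta}$. In both cases $P_i(t_0)=o(\kappa)$. On $[t_0,t]$, the difference $\bar V_i-\bar V_k$ varies by at most $Cw_{ik}\beta^{-1/2}=o(\kappa)$. Hence
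\begin{equation}\label{U}
U(\tau)=U(t_0)+2P_i(\tau)+o(\kappa),\qquad t_0\le\tau\le t.
\end{equation}

Assume for contradiction that $|P_i(t)|\ge\kappa/2$. Then $|U(t)-U(t_0)|\ge\kappa/2$, so $|U(t_1)|\ge\kappa/4$ for some $t_1\in\{t_0,t\}$. We have $\dot y=\mathsf MU$, where $\mathsf M$ is the average of the Hessian of $\langle v\rangle$ over the segment from $V_k$ to $V_i$. Thus $c_2\le\mathsf M\le1$ for a constant $c_2\in(0,1)$.

Move from $t_1$ into $[t_0,t]$, and let $t_2$ be the first time at which $|U-U(t_1)|=c_2\kappa/8$. Let $e=U(t_1)/|U(t_1)|$. Between $t_1$ and $t_2$ we have $\dot y\cdot e\ge c_2\kappa/8$. Therefore, by \eqref{f2} and \eqref{okappa},
\[
|P_i(t_2)-P_i(t_1)|\le\frac CN\bigg|\int_{t_1}^{t_2}\frac{\mathrm d\tau}{(r+|y\cdot e|)^2}\bigg|\le\frac C{Nr\kappa}=o(\kappa).
\]
By \eqref{U}, it follows that $U(t_2)-U(t_1)=o(\kappa)$. This contradicts the choice of $t_2$ and finishes the proof.
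\end{proof}

\appendix
\section{Appendix}
\begin{proof}[Proof of Corollary~\ref{cor}]
The statement about $k$ particles follows from Theorem~\ref{main}, because the $\bar Z_i(t)$ are independent with law $f(t)$. By \eqref{bilip},
\[
W_1(\mu^N(t),f(t))\le\max_i|Z_i(t)-\bar Z_i(t)|+CW_1(\mu^N(0),f_0).
\]
Since $\|\varphi_r*K_u\|_{L^2}^2\le C/r$, independence gives $\EE\|F_0^N-\varphi_r*F_0\|_{L^2}^2\le C/(Nr)$. By Theorem~\ref{main} and the law of large numbers,
\[
\eta_N:=r+\|F_0^N-F_0\|_{L^2}+\sup_{t\le T}W_1(\mu^N(t),f(t))\longrightarrow0\quad\text{in probability}.
\]
Assume that $\eta_N\le1$. Both systems conserve energy, and $\langle v\rangle$ is Lipschitz. Hence
\[
\big|\|F^N(t)\|_{L^2}^2-\|F(t)\|_{L^2}^2\big|\le C\eta_N.
\]

Fix $t$, and let $\Psi=(\Psi_E,\Psi_B)$ solve the Maxwell evolution equations with zero current and $\Psi(t)=F(t)$. Its $L^2$ norm is constant. Its components solve wave equations with source $\nabla\varrho(t)$ or zero. By Kirchhoff's formula, $\Psi(s)$ is therefore bounded and Lipschitz, uniformly for $s,t\in[0,T]$. By duality,
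\[
\big(F^N(t)-F(t),F(t)\big)_{L^2}=\big(F_0^N-F_0,\Psi(0)\big)_{L^2}-\int_0^t\big(\mathbf j^N-\mathbf j,\Psi_E\big)_{L^2}\ud s=O(\eta_N).
\]
Consequently,
\[
\|F^N(t)-F(t)\|_{L^2}^2=\|F^N(t)\|_{L^2}^2-\|F(t)\|_{L^2}^2-2\big(F^N(t)-F(t),F(t)\big)_{L^2}\le C\eta_N.\qedhere
\]
\end{proof}

\end{document}
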